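\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\calF{\mathcal{F}}
\def\calB{\mathcal{B}}
\def\BIS{\mathsf{\#BIS}}
\def\SAT{\mathsf{\#SAT}}
\def\APred{\leq_{AP}}
\def\APeq{=_{AP}}
\def\csp#1{\operatorname{\#CSP}^{\geq0}_{\leq #1}}
\def\cspu{\operatorname{\#CSP}^{\geq0}}
\def\supp{\operatorname{supp}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\KL{\operatorname{KL}}
\def\ip#1#2{\langle #1,#2\rangle}
\def\eps{\varepsilon}

\begin{document}
\title{A dichotomy for bounded degree approximate \#CSPs\\ with variable weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the approximation complexity of weighted counting constraint
satisfaction problems in which every variable occurs at most $d$ times and
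carries arbitrary weights. For every $d\geq3$ and every finite Boolean
language we prove that the problem has an FPRAS or is $\BIS$-hard, and that
the hard problems are equivalent to $\SAT$ unless the language is
logsupermodular. For $d=2$ we prove the same in the case left open by
McQuillan (2012). For strictly positive languages, the dichotomy between an
FPRAS and $\BIS$-hardness holds over every finite domain and for every
$d\geq2$. The dividing line is whether the gadgets of the language have
bounded covariance matrices. No critical case is excluded: the threshold
itself is tractable.
\end{abstract}

\section{Introduction}

An instance of a counting constraint satisfaction problem (\#CSP) consists of
variables and constraints. Each constraint applies a non-negative function,
called a \emph{signature}, to some of the variables. The task is to sum the
product of the constraints over all assignments. The Ising model on a graph is
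an example: each vertex is a Boolean variable, and each edge contributes a
fixed positive factor when its ends agree.

If variables may carry weights and may be used any number of times, then very
few Boolean languages admit an efficient approximation, and they are known
\cite{BDGJM}. Bounding the number of uses changes the picture. Weak
interactions become tractable, and the complexity changes at a phase
transition that depends on the numerical values of the signatures. For
two-state spin systems it took a long series of papers to match algorithms
with hardness at this transition. For general signatures it was not known
whether they match at all. We show that they do, apart from one family of
languages at degree two that we leave unclassified.

\subsection{Variable weights and degree bounds}

We follow the notation of McQuillan \cite{McQ}. For a finite set $\calF$ of
signatures, an instance of $\csp d(\calF)$ has constraints from $\calF$, uses
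each variable at most $d$ times, and gives a non-negative rational weight to
each value of each variable. Without the degree bound the problem is written
$\cspu(\calF)$. If $\calF$ consists of one binary signature, then
$\csp d(\calF)$ is a spin system with arbitrary external fields on multigraphs
of maximum degree $d$. The problems $\csp2(\calF)$ are Holant problems with
edge weights.

\subsection{Main result}

Our benchmarks for hardness are $\BIS$, counting independent sets in bipartite
graphs, and $\SAT$. The classes of signatures named below are defined in
Section~\ref{sec:defns}.

\begin{theorem}\label{thm:boolean}
Let $d\geq2$ and let $\calF$ be a finite set of Boolean signatures. If $d=2$,
assume that every signature in $\calF$ has basically binary support, or that
some signature in $\calF$ is not terraced. Then one of the following holds.
\begin{itemize}
\item $\csp d(\calF)$ has an FPRAS.
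\item Every signature in $\calF$ is logsupermodular and
  $\BIS\APred\csp d(\calF)$.
\item $\SAT\APeq\csp d(\calF)$.
\end{itemize}
\end{theorem}

Thus the trichotomy of \cite{BDGJM} survives every degree bound $d\geq3$,
although the tractable class is now much larger. McQuillan \cite{McQ} treated
languages that can simulate variables of unbounded degree. Two cases are new
here. One is $d=2$ with terraced signatures of basically binary support, which
he posed as an open problem. The other is $d\geq3$ with degenerate supports.
Both include all strictly positive languages, where the phase transitions
occur.

The assumption at $d=2$ excludes sets of terraced signatures in which some
support is not basically binary. Counting perfect matchings reduces to each of
these problems \cite{McQ}. That is no longer evidence of hardness, since
perfect matchings now have an FPRAS \cite{OpenAI,LM}. We do not classify this
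family in general.

\subsection{Other results}

Strictly positive languages can be classified over any domain.

\begin{theorem}\label{thm:domain}
Let $d\geq2$ and let $\calF$ be a finite set of signatures over a finite
domain, each with degenerate support (for example, each strictly positive).
Then $\csp d(\calF)$ has an FPRAS or $\BIS\APred\csp d(\calF)$.
\end{theorem}

The dividing line is easiest to state in the Boolean case. A \emph{gadget} is
an instance in which some variables of degree one are declared external. Let
$\kappa$ be the supremum, over all gadgets, of the operator norm of the
covariance matrix of the external variables.

\begin{theorem}\label{thm:kappa}
Let $d\geq2$ and let $\calF$ be a finite set of strictly positive Boolean
signatures. If $\kappa<\infty$ then $\csp d(\calF)$ has an FPRAS. If
$\kappa=\infty$ then $\BIS\APred\csp d(\calF)$.
\end{theorem}

We give no procedure for deciding whether $\kappa$ is finite. The criterion
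does, however, determine what happens exactly at a threshold.

\begin{theorem}\label{thm:closed}
Fix a finite domain and $d\geq2$, and assume that $\BIS$ has no FPRAS. Let
$\calF_1,\calF_2,\dots$ be strictly positive languages converging entrywise to
a strictly positive language $\calF$. If every $\csp d(\calF_n)$ has an FPRAS
then so does $\csp d(\calF)$.
\end{theorem}

The new cases of Theorems \ref{thm:boolean}--\ref{thm:kappa} come from one
statement, Theorem~\ref{thm:criterion}. It also classifies the union of a
strictly positive language with any language that has an FPRAS under variable
weights.

Our algorithm is a two-step Gibbs sampler in which each constraint issues a
noisy report on its arguments. Imagine reading the reports in a random order.
A constraint whose report has been read no longer couples its arguments, so
they behave like external variables of a gadget. The $s$th report is
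exchangeable with the earlier ones. It therefore explains only an
$O(\kappa/s)$ fraction of the remaining variance of any function, and the
product of these losses is polynomial.

For hardness, a gadget with covariance $\chi$ becomes unstable when copies of
it are joined at random by interactions of strength about $1/\chi$. When
$\chi$ is large, interactions this weak keep a second moment calculation under
control, whatever the gadget is. We do not know how many phases result. The
reduction uses its oracle to search for a modification with two.

\subsection{Related work}

Languages with variable weights and unbounded degree were classified by
Bulatov et al.\ \cite{BDGJM} in the Boolean case and by Chen et al.\
\cite{CDG} over larger domains. Bounded degree results for Boolean relations
are in \cite{DGJR,GGY}. The closest earlier work is \cite{McQ}. Besides the
results quoted in Section~\ref{sec:reductions}, it gives an FPRAS for a
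signature that is close enough to constant. Chen and Liu \cite{CL} recently
gave curvature conditions that suffice for an FPRAS for a wide range of degree
two problems. Whether $\BIS$ has an FPRAS is open; see \cite{LY} for recent
progress.

For antiferromagnetic two-state spin systems the threshold is uniqueness on
the regular tree \cite{Weitz,Sly,LLY,SS}. Chen, Chen, Yin and Zhang
\cite{CCYZ} proved polynomial mixing at the threshold for the hard-core and
Ising models. Hardness results for antiferromagnetic multi-spin systems are in
\cite{GSV}. These results identify thresholds explicitly, which ours do not.

Several of our tools are borrowed. Bounded covariance is a form of spectral
independence \cite{ALO}, and the reports are auxiliary variables in the style
of Edwards and Sokal \cite{ES}. Tracking variance while information is
revealed is the localization method of Chen and Eldan \cite{CE}. A loss rate
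of order $1/t$ is also what gives polynomial bounds in \cite{CCYZ}. The second
moment method on random bipartite gadgets comes from \cite{MWW,Sly,GSV}, and
the first moment of a random lift is the Bethe free energy \cite{Von}. Gadgets
with two balanced phases were used to prove $\BIS$-hardness in \cite{GJ,CGG}.

\section{Definitions}\label{sec:defns}

\subsection{Signatures}

Fix a finite domain $D$. The \textbf{Boolean} domain is $\{0,1\}$. A
\textbf{signature} on a finite set $V$ is a function $F:D^V\to\R_p$, where
$\R_p$ denotes the non-negative polynomial-time computable reals. We assume
that no signature is identically zero, since an instance using such a
signature has value zero. For an assignment $p$ to some of the variables, the
\textbf{pinning} $F_p$ is the resulting function of the other variables. The
support $\supp(F)$ is \textbf{degenerate} if it is a Cartesian product of
relations of arity one. It is \textbf{basically binary} if it is a Cartesian
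product of relations of arity at most two.

Let $F$ be Boolean. It is \textbf{logsupermodular} if
$F(x\wedge y)F(x\vee y)\geq F(x)F(y)$ for all $x,y$. It is \textbf{terraced}
if, whenever $F_p$ is identically zero and $p',p''$ are each obtained from $p$
by flipping one value, $F_{p'}$ and $F_{p''}$ are linearly dependent. The class
\textbf{Weighted-NEQ-conj} consists of products of unary signatures,
equalities and disequalities.

\subsection{Instances and gadgets}

The \textbf{degree} of a variable is its number of occurrences in constraints,
counted with multiplicity. The weight of a configuration is the product of the
constraints and the variable weights. The \textbf{value} of an instance is the
sum of these weights. If it is positive, normalising gives a distribution on
configurations. Variable weights can pin a variable, or restrict it to a
subset of $D$.

Fix $\calF$ and $d\geq2$. Let $E\subseteq D$ have two elements, which we
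identify with $0$ and $1$. An \textbf{$E$-gadget} is an instance of positive
value, with real variable weights allowed, in which some variables of degree
one are declared \textbf{external} and are restricted to $E$. Its signature
gives the total weight of each assignment to the external variables. We do not
distinguish gadget signatures that differ by a constant factor. Gadgets are
joined by identifying two external variables, which creates a variable of
degree two. Define
\[ \kappa(E)=\sup\|\Cov(\text{external variables})\|, \]
where the supremum is over $E$-gadgets and $\|\cdot\|$ is the operator norm.

For a distribution $\mu$ on $\{0,1\}^r$ and $\lambda\in\R^r$, let $\mu_\lambda$
be the distribution proportional to $\mu(x)e^{\ip\lambda x}$. We write $\KL$
for relative entropy. We will use the following consequence of the
Cauchy--Schwarz inequality, for a random variable $f$ and a random vector $z$:
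\begin{equation}\label{eq:bessel}
\textstyle\sum_i\Cov(f,z_i)^2\leq\|\Cov(z)\|\Var(f).
\end{equation}

\subsection{Approximation complexity}

An \textbf{FPRAS} approximates the value within a factor $e^{\pm\eps}$, with
probability at least $3/4$, in time polynomial in the input size and $1/\eps$.
As in \cite{DGGJ}, $X\APred Y$ means that $X$ has an FPRAS that uses an
approximation scheme for $Y$ as an oracle, with inverse polynomial error
parameters. We write $\APeq$ for reductions in both directions.

We take medians to make failure probabilities exponentially small, and we
replace numbers in $\R_p$ by rationals with exponentially small relative error,
without further comment. Since weights can pin variables, all our problems are
self-reducible. Approximate counting and approximate sampling are therefore
interreducible \cite{JVV}.

\section{Reductions}\label{sec:reductions}

This section deals with languages for which the degree bound makes no
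difference. We first collect known results.

\begin{lemma}\label{lem:known}
Let $\calF$ be a finite set of Boolean signatures.
\begin{enumerate}
\item \cite[Lemma 11]{McQ} $\cspu(\calF)\APred\SAT$.
\item \cite[Theorem 10.2]{BDGJM}, \cite[Lemma 10]{McQ} If $\calF$ is contained
  in Weighted-NEQ-conj then $\cspu(\calF)$ has an FPRAS. Otherwise
  $\BIS\APred\cspu(\calF)$, and $\SAT\APred\cspu(\calF)$ if some signature is
  not logsupermodular.
\item \cite[Theorem 2]{McQ} If some signature is not terraced, then the
  conclusions of part 2 hold with $\csp2(\calF)$ in place of $\cspu(\calF)$.
\end{enumerate}
\end{lemma}

The next lemma is a variant of \cite[Theorem 4]{McQ}.

\begin{lemma}\label{lem:fanout}
If a finite Boolean language $\calF$ has a signature with non-degenerate
support, then $\cspu(\calF)\APred\csp3(\calF)$.
\end{lemma}
\begin{proof}
Take a pinning that is minimal subject to having non-degenerate support. By
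\cite[Lemma 17]{McQ}, applied to that support, it has arity two or is
supported on two complementary tuples. Summing out all but two variables
leaves a binary signature with non-degenerate support. This support consists
of two complementary tuples and at most one more. Exponentially large variable
weights remove the extra tuple; this is $h$-maximisation
\cite[Lemmas 8, 9 and 12]{McQ}. After reweighting we have equality or
disequality, and two disequalities in series give equality. Now replace a
variable with $k$ occurrences by $k$ copies joined in a path by equalities.
\end{proof}

\section{Splittings}

We separate a signature into a part that may contain zeros and a strictly
positive interaction.

Suppose the variables of $F$ are partitioned into \textbf{blocks} $b$ with
$\supp(F)=\prod_bR_b$. Fix a block $b$. Let $y^0,y^1\in\prod_{b'\neq b}R_{b'}$
differ in exactly one variable, and let $w>0$. The function
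\[ \tau(x_b)=\frac{wF(x_b,y^1)}{F(x_b,y^0)+wF(x_b,y^1)}\qquad(x_b\in R_b) \]
is a \textbf{test} of $b$. It \textbf{uses} the set $E$ of the two values on
which $y^0$ and $y^1$ differ.

A \textbf{splitting} of $F$ consists of such a partition, a signature $H_b$
with support $R_b$ for each block, a list of \textbf{features}
$\phi_1,\dots,\phi_k$, and a strictly positive signature $P$ on $\{0,1\}^k$.
Each feature is a function $R_b\to\{0,1\}$ for some block $b$. We require:
\begin{itemize}
\item[(S1)] $F(x)=P(\phi_1(x),\dots,\phi_k(x))\prod_bH_b(x_b)$ for
  $x\in\supp(F)$.
\item[(S2)] Every positive function of the features of $b$ is, on $R_b$, a
  product of positive functions of single variables.
\item[(S3)] Every feature of $b$ is a linear combination of $1$ and tests
  of $b$.
\end{itemize}
Every signature has the \emph{trivial} splitting, with one block and no
features.

\begin{lemma}\label{lem:split}
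(a) A signature with degenerate support has a splitting whose blocks have size
one. (b) A terraced Boolean signature with basically binary support has a
splitting whose blocks have size at most two.
\end{lemma}
\begin{proof}
Write $\supp(F)=\prod_bR_b$. In (a) the blocks are single variables. In (b) a
block is a single variable, or a pair for which $R_b$ is not degenerate. Call
$x_b,x'_b\in R_b$ \emph{equivalent} if $F_{x_b}$ and $F_{x'_b}$ are
proportional. Fix $x^*\in\supp(F)$, and let $H_b$ be the pinning of $F$ by
$x^*$ outside $b$. Changing one block to an equivalent configuration does not
change $F/\prod_bH_b$. So (S1) holds provided that the features of each block
determine its equivalence class. We put $P=1$ on feature vectors that do not
occur.

(a) For each pair $y^0,y^1$ as in a test, put
$\rho(x_b)=F(x_b,y^1)/F(x_b,y^0)$. The features of $b$ are the indicators of
the level sets of all these ratios. The set $\prod_{b'\neq b}R_{b'}$ is
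connected under changes of one variable, so values with the same features are
equivalent. Condition (S2) is trivial. The tests belonging to $\rho$ are the
functions $\rho/(\rho+w^{-1})$. Cauchy matrices are non-singular, so these span
all functions of $\rho$. This gives (S3).

(b) If $b$ is a pair, then $R_b$ omits some $p\in\{0,1\}^2$ and contains both
neighbours of $p$. These neighbours are equivalent because $F$ is terraced.
Hence every block has at most two classes, and if it has two then one can pass
between them by changing one variable. Give a block with two classes one
feature $\phi$: the value of $x_b$ for a single variable, and the Hamming
distance from $p$, minus one, for a pair. A positive function of $\phi$ has the
form $\alpha t^\phi$, which gives (S2).

For (S3), take inequivalent $x_b,x'_b$. The ratio $F(x_b,y)/F(x'_b,y)$ is a
non-constant function of $y$ that depends only on the classes of the blocks of
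$y$. It therefore changes under some change of one variable of $y$, and this
gives a non-constant test of $b$. A test depends only on the class of $x_b$, so
$\phi$ is an affine function of this test.
\end{proof}

\section{Main theorem}

Fix a splitting of each signature in $\calF$. Let $\calB$ be the set of all the
signatures $H_b$. Call a two-element set $E\subseteq D$ \textbf{active} if it
is used by a non-constant test.

\begin{theorem}\label{thm:criterion}
Let $d\geq2$ and suppose that $\csp d(\calB)$ has an FPRAS.
\begin{enumerate}
\item If $\kappa(E)<\infty$ for every active $E$, then $\csp d(\calF)$ has an
  FPRAS.
\item If $\kappa(E)=\infty$ for some active $E$, then
  $\BIS\APred\csp d(\calF)$. If in addition $D=\{0,1\}$ and some signature in
  $\calF$ is not logsupermodular, then $\SAT\APeq\csp d(\calF)$.
\end{enumerate}
\end{theorem}

Part 1 is proved in Section~\ref{sec:fpras} and part 2 in Sections
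\ref{sec:flat} and \ref{sec:hard}.

\begin{proof}[Proof of Theorems \ref{thm:boolean}, \ref{thm:domain} and
\ref{thm:kappa}]
If all blocks have size one then $\csp d(\calB)$ is trivial. If all blocks have
size at most two and $d=2$, its instances are disjoint unions of paths and
cycles, which are evaluated by multiplying matrices. So
Theorem~\ref{thm:boolean} follows from this table.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
degree & signatures & result used\\
\hline
$d\geq3$ & all supports degenerate & Lemma \ref{lem:split}(a), Theorem \ref{thm:criterion}\\
$d\geq3$ & some support not degenerate & Lemmas \ref{lem:known} and \ref{lem:fanout}\\
$d=2$ & all terraced, all supports basically binary & Lemma \ref{lem:split}(b), Theorem \ref{thm:criterion}\\
$d=2$ & some signature not terraced & Lemma \ref{lem:known}\\
\hline
\end{tabular}
\end{center}
Theorems \ref{thm:domain} and \ref{thm:kappa} follow from
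Lemma~\ref{lem:split}(a) and Theorem~\ref{thm:criterion}. For
Theorem~\ref{thm:kappa}, note that if $\{0,1\}$ is not active then every
signature is a product of unary signatures, and so $\kappa\leq1/4$.
\end{proof}

To classify the union of a strictly positive language with a language that has
an FPRAS, give the signatures of the latter their trivial splittings.

\section{Tractable problems}\label{sec:fpras}

Assume that $\kappa(E)<\infty$ for every active $E$. Constants in this section
depend only on $\calF$ and $d$.

Write $|o-z|$ for Hamming distance. Choose a rational $\delta\in(0,1)$ such
that the interaction $P$ of each splitting can be written as
\[ P(z)=\sum_{o\in\{0,1\}^k}\tilde P(o)\,\delta^{|o-z|}
   \qquad\text{with }\tilde P>0. \]
Every small enough $\delta$ works, because the matrix $(\delta^{|o-z|})$ tends
to the identity as $\delta\to0$.

Take an instance with positive value and constraints $1,\dots,m$. Let $x$ be a
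random configuration, and let $\phi_c=(\phi_{c,j})_j$ be the features of
constraint $c$ at $x$. Given $x$, each constraint independently issues a
\textbf{report} $o_c$, with probability
\[ \tilde P_c(o_c)\,\delta^{|o_c-\phi_c|}/P_c(\phi_c). \]
These probabilities are at least some constant $\rho>0$. For a set $S$ of
constraints, conditioning on $o_S=(o_c)_{c\in S}$ replaces the factor
$P_c(\phi_c)$ by $\delta^{|o_c-\phi_c|}$ for each $c\in S$.

\begin{lemma}\label{lem:features}
There is a constant $K$ such that, for every $S$ and $o_S$, the covariance
matrix of $(\phi_{c,j})_{c\in S,j}$ conditional on $o_S$ has norm at most $K$.
\end{lemma}
\begin{proof}
Let $\nu$ be the law of $x$ given $o_S$. By (S3), fix an expression for each
feature of each signature as a constant plus a linear combination of
non-constant tests. Finitely many tests appear. By the triangle inequality for
standard deviations, it suffices to prove the following. Let $\tau$ be a
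non-constant test of a block $b$ of $F\in\calF$, using the set $E$. Then for
all real $u_c$,
\begin{equation}\label{eq:test}
\Var_\nu\Big(\sum_cu_c\,\tau(x_{c,b})\Big)\leq\kappa(E)\sum_cu_c^2,
\end{equation}
where $c$ ranges over the constraints in $S$ with signature $F$, and $x_{c,b}$
is the configuration of block $b$ of $c$.

We build an $E$-gadget. Delete each $c\in S$, and insert one new copy of its
signature for each of its blocks $b'$. This copy has the original variables in
block $b'$. Its other positions hold fresh variables, pinned to a point of the
support. There is one exception. If the signature is $F$ and $b'=b$, pin the
fresh variables according to the pair $y^0,y^1$ defining $\tau$. Leave free the
one variable $y_c$ on which this pair differs, give it weights $(1,w)$ on $E$,
and declare it external. The degrees of the original variables are unchanged.

By (S1), after summing out its fresh variables each copy contributes $H_{b'}$
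times a positive function of the features of $b'$. By (S2) we can change the
variable weights so that the copies made from $c$ together contribute
$\delta^{|o_c-\phi_c|}\prod_{b'}H_{b'}$. The original variables then have law
$\nu$, and $\E[y_c\mid x]=\tau(x_{c,b})$. So the left side of \eqref{eq:test}
is at most $\Var(\sum_cu_cy_c)\leq\kappa(E)\sum_cu_c^2$.
\end{proof}

\begin{lemma}\label{lem:gap}
There is a constant $A$ such that, for every function $f$ of $x$,
\[ \Var(f)\leq(em)^A\;\E\Var(f\mid o_1,\dots,o_m). \]
\end{lemma}
\begin{proof}
Let $V_s=\E\Var(f\mid o_S)$, where $S$ is a uniformly random set of $s$
constraints, independent of $x$ and the reports. Removing a uniformly random
element of $S$ leaves a uniformly random set of size $s-1$. So the law of total
variance gives
\begin{equation}\label{eq:step}
V_{s-1}-V_s=\frac1s\,\E\sum_{c\in S}
   \Var\big(\E[f\mid o_S]\;\big|\;o_{S\setminus\{c\}}\big).
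\end{equation}

Fix $S$, $c$ and $o_{S\setminus\{c\}}$. For a possible report $o$ of $c$, let
$\nu_o$ be the law of $x$ given also that $o_c=o$, and let
$g(o)=\E_{\nu_o}f$. Let $o^j$ be $o$ with bit $j$ flipped. Then $\nu_{o^j}$ is
$\nu_o$ reweighted by a factor $r$ that equals $\delta$ if $\phi_{c,j}=o_j$ and
$\delta^{-1}$ otherwise. Hence
\[ |g(o^j)-g(o)|=\frac{|\Cov_{\nu_o}(f,r)|}{\E_{\nu_o}r}
   \leq\delta^{-2}\,|\Cov_{\nu_o}(f,\phi_{c,j})|. \]
Let $k$ bound the number of features of a signature. Any two reports are joined
by a path of at most $k$ flips, and each report has conditional probability at
least $\rho$. Therefore
\[ \Var(g(o_c))\leq k\sum_{o,j}\big(g(o^j)-g(o)\big)^2
   \leq\frac{k}{\rho\delta^4}\,\E_{o_c}\sum_j\Cov_{\nu_{o_c}}(f,\phi_{c,j})^2. \]

Substitute this in \eqref{eq:step}. All the covariances are now conditional on
the same information $o_S$, so \eqref{eq:bessel} and Lemma~\ref{lem:features}
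apply. With $A=kK/(\rho\delta^4)$ we obtain
\[ V_{s-1}-V_s\leq\frac{k}{s\rho\delta^4}\,
   \E\sum_{c\in S}\sum_j\Cov(f,\phi_{c,j}\mid o_S)^2\leq\frac As\,V_s. \]
Thus $V_0\leq V_m\prod_{s=1}^m(1+A/s)\leq(em)^AV_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}, part 1]
Consider the Markov chain that draws all the reports given $x$, and then draws
a new $x$ given the reports. It is reversible with respect to the distribution
of the instance, and its eigenvalues are non-negative. Its Dirichlet form at
$f$ is $\E\Var(f\mid o_1,\dots,o_m)$. By Lemma~\ref{lem:gap} its spectral gap
is at least $(em)^{-A}$. Every positive stationary probability is at least
exponentially small in a polynomial of the input size. So the chain mixes in
polynomial time from any configuration of positive weight.

Drawing the reports is easy. Given all the reports, $x$ has the distribution of
an instance of $\csp d(\calB)$: replace each constraint by its signatures
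$H_b$, and absorb the powers of $\delta$ into the variable weights by (S2).
(The factors in (S2) can be taken in $\R_p$ here, since their logarithms solve
a fixed linear system with integer coefficients.) The FPRAS for $\csp d(\calB)$
lets us sample from this distribution with any inverse polynomial error.

The instances over $\calB$ have the same configurations of positive weight as
the given instance. So the same FPRAS detects value zero, and otherwise finds a
starting state by successive pinning. We have an approximate sampler for every
instance, and hence an FPRAS.
\end{proof}

\section{Gadgets with more than one phase}\label{sec:flat}

In this section and the next, $E$ is an active set with $\kappa(E)=\infty$, and
``gadget'' means $E$-gadget.

\subsection{Links}

A strictly positive binary signature $W$ can be reweighted to $e^{Jxy}$, where
\[ J=J(W)=\log\frac{W(0,0)W(1,1)}{W(0,1)W(1,0)}. \]
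A gadget with signature $e^{Jxy}$ is a \textbf{link} of strength $J$.

\begin{lemma}\label{lem:links}
There are $J_0>0$ and $\sigma\in\{1,-1\}$ such that the following hold for all
$0<J\leq J_0$.
\begin{enumerate}
\item There is a link of strength $J$.
\item If $D=\{0,1\}$ and some signature in $\calF$ is not logsupermodular,
  there is a link of strength $-J$.
\item There is a gadget with external variables $x,y,t$ that becomes a link of
  strength $\sigma J$ when $t$ is summed out, and in which
  \[ \Pr(t=1\mid x,y)=\omega_0+\omega_1x+\omega_2y+\omega_3xy
     \qquad\text{with}\quad|\omega_2|+4|\omega_3|<|\omega_1|. \]
\end{enumerate}
In parts 1 and 2 the formula is fixed, and its weights can be found to any
inverse polynomial accuracy in polynomial time.
\end{lemma}
\begin{proof}
(1) Take a non-constant test using $E$, given by $F,b,y^0,y^1$, and fix
$x^*\in R_b$. For $s\in[0,1]$ and $i,j\in\{0,1\}$ put
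\[ W_s(i,j)=\sum_{x_b\in R_b}s^{|x_b-x^*|}F(x_b,y^i)F(x_b,y^j), \]
with $0^0=1$. This is the signature of a gadget made of two copies of $F$
sharing block $b$, and it is strictly positive. We have $J(W_0)=0$. For $s>0$
the Cauchy--Schwarz inequality gives $J(W_s)>0$, because the test is not
constant. Also $J(W_s)$ is Lipschitz in $s$. So all small positive strengths
occur, and a search over a grid finds $s$.

(2) By \cite[Lemma 15]{McQ}, a minimal pinning that is not logsupermodular is
supported within $\{\mathbf0,x,\bar x,\mathbf1\}$ for some non-constant $x$,
where $\bar x$ is the complement of $x$. Keep one variable where $x$ is $0$ and
one where $x$ is $1$, and sum out the others. The result is a non-negative
$2\times2$ matrix $W'$ with negative determinant. Argue as in (1) with the
strictly positive matrix $W_sW'W_s$.

(3) If each row of a covariance matrix of Boolean variables has at most one
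non-zero entry off the diagonal, its norm is at most $1/2$. So some gadget has
external variables $x,z,t$ with $\Cov(x,z)\neq0$ and $\Cov(x,t)\neq0$. Sum out
its other external variables. Join $z$ to a new variable $y$ by a link of
strength $J'>0$. After summing out $z$ and $t$, the strength between $x$ and
$y$ is
\[ \log\E[e^{J'z}\mid x=1]-\log\E[e^{J'z}\mid x=0]. \]
This is continuous in $J'$, vanishes at $J'=0$, and otherwise has the sign
$\sigma$ of $\Cov(x,z)$. The coefficient $\omega_1$ is non-zero and does not
depend on $J'$. The coefficients $\omega_2$ and $\omega_3$ tend to zero with
$J'$. Reweighting $x$ and $y$ does not affect these coefficients.
\end{proof}

For $p,q\in[0,1]$ let $p\otimes q$ denote the law of two independent bits with
means $p$ and $q$. For a given $J$ define
\[ \beta(p,q)=\max_\gamma\big\{J\gamma(1,1)-\KL(\gamma\,\|\,p\otimes q)\big\}, \]
where $\gamma$ ranges over laws on $\{0,1\}^2$ with means $p$ and $q$. Let
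$\gamma_{p,q}$ be the maximiser.

\begin{lemma}\label{lem:beta}
The following hold when $|J|$ is less than an absolute constant.
\begin{enumerate}
\item $\beta$ is smooth on $[0,1]^2$, and the second derivatives of
  $\beta(p,q)-Jpq$ are $O(J^2)$, uniformly. The partial derivatives of
  $\gamma_{p,q}(1,1)$ are at most $2$ in absolute value.
\item For $p,q\in(0,1)$, the density $\psi=\gamma_{p,q}/(p\otimes q)$ can be
  written as
  \[ \psi(x,y)=e^{Jxy+ux+vy+a}=1+\theta(x-p)(y-q), \]
  where $|\theta|\leq2|J|$, $\;\beta(p,q)=-(up+vq+a)$ and
  $\nabla\beta(p,q)=-(u,v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p,q\in(0,1)$ the maximiser is strictly positive, and the first order
condition says that $g=\gamma_{p,q}(1,1)$ satisfies
\[ g(1-p-q+g)=e^J(p-g)(q-g). \]
At $J=0$ this equation reduces to $g-pq=0$. By the implicit function theorem,
$g$ extends to an analytic function of $(p,q,J)$ on a neighbourhood of
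$[0,1]^2\times\{0\}$. We have $\beta=0$ at $J=0$, and
$\partial\beta/\partial J=g$. Part 1 follows.

The first order condition gives the first expression for $\psi$, and hence the
value of $\beta$. The marginal constraints give the second expression. Note
that
\[ \theta=\psi(0,0)\psi(1,1)-\psi(0,1)\psi(1,0). \]
If $J>0$ then $\theta=(e^J-1)\psi(0,1)\psi(1,0)$ is positive, so the last two
factors are at most $1$. The case $J<0$ is symmetric. Hence
$|\theta|\leq e^{|J|}-1\leq2|J|$.

Finally, the Gibbs variational inequality gives, for all $p',q'$,
\[ \beta(p',q')\leq\log\big(1+\theta(p'-p)(q'-q)\big)-(up'+vq'+a), \]
with equality at $(p,q)$. The two sides have the same gradient there.
\end{proof}

\subsection{Random lifts}

Fix constants $c\in[0,1]$, $\Delta\in(0,1]$ and $C$. A gadget with $N$ external
variables is \textbf{flat} if the average $M$ of its external variables
satisfies
\[ \Pr(M\leq c-\Delta)\geq N^{-C}\qquad\text{and}\qquad
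   \Pr(M\geq c+\Delta)\geq N^{-C}. \]
For a gadget whose external variables have law $\mu$, put
$\chi=\sup_\lambda\|\Cov(\mu_\lambda)\|$. This is finite.

\begin{lemma}\label{lem:lift}
There is a number $\chi_0$, depending only on $J_0$, with the following
property. Suppose that some gadget with strictly positive signature has
$\chi\geq\chi_0$. Then there are rational constants $c,\Delta,C$ and, for all
large $N$, a random gadget with $N$ external variables that is flat with
probability at least $N^{-C}$. It has size $O(N)$, its formula can be sampled
in polynomial time, and its variable weights come from a fixed finite list.
\end{lemma}
\begin{proof}
Let the gadget have $r$ external variables with law $\mu$. After reweighting we
may assume that $\|\Cov(\mu)\|\geq\chi/2$. Put $J=4\sigma/\chi$. We take
$\chi_0$ large enough that $|J|\leq J_0$, that Lemma~\ref{lem:beta} applies,
and that the two conditions on $\chi$ below hold.

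\medskip\noindent\emph{Step 1: two maximisers.}
For $p\in[0,1]^r$ let $S(p)$ be the maximum of $-\KL(U\|\mu)$ over laws $U$ on
$\{0,1\}^r$ with mean $p$. This function is continuous and concave. At the mean
$p^0$ of $\mu$ its Hessian is $-\Cov(\mu)^{-1}$. Define
\[ \Phi(p,q)=S(p)+S(q)+\sum_{i=1}^r\beta(p_i,q_i). \]
Let $z$ be a unit top eigenvector of $\Cov(\mu)$. By Lemma~\ref{lem:beta}, the
second derivative of $\Phi$ at $(p^0,p^0)$ in the direction $(z,\sigma z)$ is
at least
\[ -4/\chi+2|J|-O(J^2)=4/\chi-O(\chi^{-2}). \]
The implied constant is absolute, so this is positive for large $\chi$. Thus
$\Phi$ lies strictly below its concave envelope at the interior point
$(p^0,p^0)$. An affine function supporting the envelope there must touch $\Phi$
at two or more points. So there are $h,h'\in\R^r$ for which
\[ \Phi(p,q)+\ip hp+\ip{h'}q \]
attains its maximum $\Phi^*$ at distinct points $(p^1,q^1)$ and $(p^2,q^2)$.
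Since $\Phi$ is symmetric, we may exchange the roles of $p$ and $q$ if
necessary and find an index $i_0$ with
\begin{equation}\label{eq:coordinate}
|p^1_{i_0}-p^2_{i_0}|\geq|q^1_{i_0}-q^2_{i_0}|,\qquad p^1_{i_0}\neq p^2_{i_0}.
\end{equation}

\medskip\noindent\emph{Step 2: the lift.}
Take $N$ left copies of the gadget, reweighted by $h$, with external variables
$X^1,\dots,X^N$. Take $N$ right copies, reweighted by $h'$, with external
variables $Y^1,\dots,Y^N$. Choose independent uniform permutations
$\pi_1,\dots,\pi_r$. Join $X^n_i$ to $Y^{\pi_i(n)}_i$ by the gadget of
Lemma~\ref{lem:links}(3), with its variable $x$ on the left. The external
variables of the lift are the $N$ variables $t$ on the links with $i=i_0$. Up
to a constant factor, the total weight of $(X,Y)$ is
\[ w(X,Y)=\prod_n\mu(X^n)e^{\ip h{X^n}}\mu(Y^n)e^{\ip{h'}{Y^n}}
          \prod_{i,n}\exp\big(JX^n_iY^{\pi_i(n)}_i\big). \]
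Let $Z=\sum_{X,Y}w(X,Y)$.

Fix $s\in\{1,2\}$ and write $(p,q)=(p^s,q^s)$. Since $\beta$ is differentiable
and $S$ is concave, $p$ maximises $S(\cdot)+\ip\lambda\cdot$, where
$\lambda_i=h_i+\partial_1\beta(p_i,q_i)$. So $p$ is the mean of
$\mu^s:=\mu_\lambda$. In particular $p$ is interior, and
$S(p)+\ip\lambda p=\log\E_\mu e^{\ip\lambda x}$. Define $\mu'^s$ from $q$ in
the same way.

Let $\gamma^s_i=\gamma_{p_i,q_i}$, and let $\psi^s_i,u_i,v_i,a_i$ be given by
Lemma~\ref{lem:beta}(2). Then $h=\lambda+u$, and similarly on the right. Move
the factors $e^{u_iX^n_i}$ and $e^{v_iY^n_i}$ onto the links. Using
$\beta(p_i,q_i)=-(u_ip_i+v_iq_i+a_i)$ to identify the constant, we get
\begin{equation}\label{eq:reparam}
w(X,Y)=e^{N\Phi^*}\prod_n\mu^s(X^n)\mu'^s(Y^n)
       \prod_{i,n}\psi^s_i\big(X^n_i,Y^{\pi_i(n)}_i\big).
\end{equation}
Say that $(X,Y)$ is \emph{in phase $s$} if, for each $i$, the empirical law of
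the pairs $(X^n_i,Y^{\pi_i(n)}_i)$ is entrywise within $N^{-1/2}$ of
$\gamma^s_i$. Let $Z_s$ be the total weight of phase $s$.

\medskip\noindent\emph{Step 3: moments.}
We use the method of types. By Stirling's formula, $N$ independent samples from
a fixed positive law $\nu$ have a given empirical law $U$ with probability
$e^{-N\KL(U\|\nu)+O(\log N)}$. Likewise, suppose two sequences have empirical
laws $U$ and $U'$. A uniform permutation pairs them with a given realisable
joint empirical law $\Gamma$ with probability
$e^{-N\KL(\Gamma\|U\otimes U')+O(\log N)}$. There are polynomially many
empirical laws. So the definitions of $S$ and $\beta$ give
\begin{equation}\label{eq:first}
\E Z\leq N^{O(1)}e^{N\Phi^*}.
\end{equation}

Now take $k\leq4$ configurations, the $l$th in phase $s_l$. Let $U$ and $U'$ be
their joint empirical laws on the left and right copies. These are laws on
$(\{0,1\}^r)^k$, and we write $U_i,U'_i$ for their marginals at coordinate $i$.
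Let $\Gamma_i$ be the joint empirical law on the links with index $i$. Put
\[ I=\KL\Big(U\,\Big\|\bigotimes_l\mu^{s_l}\Big),\qquad
   I'=\KL\Big(U'\,\Big\|\bigotimes_l\mu'^{s_l}\Big). \]
By \eqref{eq:reparam}, $e^{-kN\Phi^*}\E\prod_lZ_{s_l}$ is a sum, over the
realisable $(U,U',\Gamma)$ consistent with the phases, of terms
$e^{N\Psi+O(\log N)}$, where
\[ \Psi=-I-I'+\sum_i\Big(\E_{\Gamma_i}\log\prod_l\psi^{s_l}_i
        -\KL(\Gamma_i\|U_i\otimes U'_i)\Big). \]

For $k=2$ and phases $1,2$, we have $\Psi=0$ at $U=\mu^1\otimes\mu^2$,
$U'=\mu'^1\otimes\mu'^2$, $\Gamma_i=\gamma^1_i\otimes\gamma^2_i$. All these
laws are strictly positive. Rounding gives a realisable choice within $O(1/N)$
of them, and there $\Psi\geq-O(1/N)$. Hence
\begin{equation}\label{eq:lower}
\E[Z_1Z_2]\geq N^{-O(1)}e^{2N\Phi^*}.
\end{equation}

Next let $k=4$, with phases $1,1,2,2$. For non-empty $L\subseteq\{1,2,3,4\}$
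define $m_L\in\R^r$ by
\[ m_{L,i}=\E_U\prod_{l\in L}\big(x^{(l)}_i-p^{s_l}_i\big), \]
and define $m'_L$ from $U'$ and $q$ similarly. Apply the Gibbs variational
inequality to the $i$th summand of $\Psi$, and expand using
Lemma~\ref{lem:beta}(2). The summand is at most
\[ \log\E_{U_i\otimes U'_i}\prod_l\psi^{s_l}_i
   \leq\sum_{L\neq\emptyset}(2|J|)^{|L|}\,|m_{L,i}\,m'_{L,i}|. \]
The terms with $|L|=1$ are $O(1/N)$, by the definition of a phase.

For the other terms we use the definition of $\chi$. It bounds the Hessian of
the logarithmic moment generating function of $\mu^s$ everywhere. So
$\E_{\mu^s}e^{\ip\zeta{x-p^s}}\leq e^{\chi|\zeta|^2/2}$ for all $\zeta\in\R^r$.
Condition on all but one of the configurations indexed by $L$. The conditioned
factors have absolute value at most $1$, so the same bound holds for the vector
$(\prod_{l\in L}(x^{(l)}_i-p_i^{s_l}))_i$ under $\bigotimes_l\mu^{s_l}$. The
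variational inequality now gives $\ip\zeta{m_L}\leq I+\chi|\zeta|^2/2$. Taking
$\zeta=m_L/\chi$, we find $|m_L|^2\leq2\chi I$. Similarly
$|m'_L|^2\leq2\chi I'$.

There are eleven sets $L$ with $|L|\geq2$, and $2|J|\leq1$. Therefore
\[ \Psi\leq O(1/N)-(1-44J^2\chi)(I+I'). \]
Here $44J^2\chi=704/\chi$, which is at most $1$ for large $\chi$. We conclude
that
\begin{equation}\label{eq:upper}
\E[Z_1^2Z_2^2]\leq N^{O(1)}e^{4N\Phi^*}.
\end{equation}

Let $C_1\geq1$ bound the exponents in \eqref{eq:first}--\eqref{eq:upper}. By
the Paley--Zygmund inequality, $Z_1Z_2\geq\frac12N^{-C_1}e^{2N\Phi^*}$ with
probability at least $\frac14N^{-3C_1}$. By Markov's inequality,
$Z>N^{5C_1}e^{N\Phi^*}$ with probability at most $N^{-4C_1}$. Since
$Z_s\leq Z$, with probability at least $\frac18N^{-3C_1}$ both $Z_1/Z$ and
$Z_2/Z$ are at least $\frac12N^{-11C_1}$.

\medskip\noindent\emph{Step 4: reading the phase.}
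Given $(X,Y)$, the external variables of the lift are independent. In phase $s$
their average $M$ has conditional mean $M_s+O(N^{-1/2})$, where
\[ M_s=\omega_0+\omega_1p^s_{i_0}+\omega_2q^s_{i_0}
       +\omega_3\gamma^s_{i_0}(1,1). \]
By \eqref{eq:coordinate} and Lemma~\ref{lem:beta}(1),
\[ |M_1-M_2|\geq(|\omega_1|-|\omega_2|-4|\omega_3|)\,|p^1_{i_0}-p^2_{i_0}|>0. \]
Choose rational $c$ and $\Delta>0$ such that $[c-2\Delta,c+2\Delta]$ lies
strictly between $M_1$ and $M_2$. By Chebyshev's inequality, for large $N$ we
have $|M-M_s|\leq\Delta$ with conditional probability at least $1/2$ in phase
$s$. So the lift is flat, for a suitable $C$, whenever the event of Step 3
occurs.
\end{proof}

\begin{lemma}\label{lem:list}
There are rational constants $c,\Delta,C$ and a randomised algorithm with the
following property. Given a large $N$, it runs in time polynomial in $N$ and
lists gadgets with rational weights and $N$ external variables. With
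probability at least $0.99$, one of them is flat.
\end{lemma}
\begin{proof}
Take a gadget with large covariance. Attach a link of strength $J_0$ to each
external variable $x_i$, and let $y_i$ be the other end. Reweight $x_i$ so that
the law of $x$ is unchanged. The new gadget has a strictly positive signature.
Also $\E[y_i\mid x]$ is an affine function of $x_i$ with a fixed slope
$\alpha\neq0$, so $\Cov(y)\succeq\alpha^2\Cov(x)$. As $\kappa(E)=\infty$, we
can thus meet the hypothesis of Lemma~\ref{lem:lift}.

The real weights in that lemma need not be computable. But rounding each
positive weight to a multiple of $1/N$ changes all probabilities by at most a
constant factor, since the lift has size $O(N)$. There are a fixed number of
distinct weights, lying in a fixed interval, so there are polynomially many
candidates for the rounded values. Sample $O(N^C)$ formulas, and list each with
every candidate. Increasing $C$ by one absorbs the constant factor.
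\end{proof}

\section{Hard problems}\label{sec:hard}

Throughout this section we have an oracle for $\csp d(\calF)$. We first show
that many weak links simulate a quadratic interaction between averages.

\begin{lemma}\label{lem:simulate}
Suppose we are given a gadget with rational weights and $N$ external variables,
a number $\eps\in(0,1)$, and a rational quadratic polynomial $Q$ in $n$
variables whose coefficients have absolute sum at most $\Lambda$, where
$\Lambda\geq1$. Suppose that the quadratic coefficients are non-negative, or
that Lemma~\ref{lem:links}(2) applies. Let $M_1,\dots,M_n$ be independent
copies of the average of the external variables. If $N$ exceeds a fixed
polynomial in $n$, $\Lambda$ and $1/\eps$, then we can approximate
$\E e^{Q(M_1,\dots,M_n)}$ within a factor $e^{\pm\eps}$, with high probability,
in polynomial time.
\end{lemma}
\begin{proof}
Take $n$ copies of the gadget. Linear terms of $Q$ are implemented by weights
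on their external variables. For each term $J_{uv}M_uM_v$ with $J_{uv}\neq0$,
including $u=v$, add $k$ links of strength $J_{uv}/k$. The ends of each link
are independent uniformly random external variables of copies $u$ and $v$.

Fix a configuration of the $n$ copies. Let $T$ be the sum of $(J_{uv}/k)xy$
over all links, minus $\sum J_{uv}M_uM_v$. Then $T$ has mean zero and
$|T|\leq\Lambda$. Put $\eta=\eps/10$. By Hoeffding's inequality,
\[ \Pr(|T|>\eta)\leq2e^{-2k\eta^2/\Lambda^2}\leq\eta e^{-\Lambda}/20 \]
for some $k\geq\Lambda/J_0$ that is polynomial in $\Lambda$ and $1/\eps$.

Let $\nu$ be the law of the $n$ independent copies, reweighted by $e^Q$. By
Markov's inequality, with probability at least $0.95$ the links satisfy
$\nu(|T|>\eta)\leq\eta e^{-\Lambda}$. In that case $\E_\nu e^T$ lies between
$e^{-\eta}(1-\eta)$ and $e^\eta+\eta$. If $N\geq20(2kn^2)^2$, then with
probability at least $0.95$ all the ends are distinct, and we have built a
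valid instance.

Its value is $\E_\nu e^T\cdot\E e^Q$, times the $n$th power of the value of the
gadget, times computable constants. Use the oracle for the instance and for the
gadget, with weights and estimates accurate enough that their total error is
$e^{\pm\eta}$. Repeat and take the median, counting a trial with coinciding
ends as zero.
\end{proof}

A flat gadget may have many phases. The next lemma shows that a suitable
self-interaction leaves two.

\begin{lemma}\label{lem:two}
Let $K\geq1$ and $\eps\in(0,1)$. There is a number $\Lambda$, polynomial in
$K$, $1/\eps$ and $\log N$, with the following property. For a flat gadget with
$N$ external variables put $\xi=M-c$. Then there exist
\[ L\in[0,\Lambda],\quad g\in[-\Lambda,\Lambda],\quad
   \xi_-\in[-1,-\Delta^2/2],\quad\xi_+\in[\Delta^2/2,1],\quad
   a_-,a_+\in[0,\Lambda] \]
with $|a_+-a_-|\leq\log(N+1)$, such that for all $|s|\leq K$,
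\begin{equation}\label{eq:two}
\Big|\log\E e^{L\xi^2+(g+s)\xi}
   -\log\big(e^{a_-+s\xi_-}+e^{a_++s\xi_+}\big)\Big|\leq\eps.
\end{equation}
\end{lemma}
\begin{proof}
The variable $\xi$ takes at most $N+1$ values, all in $[-1,1]$. Let
$\ell(x)=\log\Pr(\xi=x)$ on these values. By flatness, there are values
$x_-\leq-\Delta$ and $x_+\geq\Delta$ at which $\ell\geq-\ell_0$, where
$\ell_0=(C+1)\log(N+1)$. Define
\[ f(L)=\max_\nu\E_{x\sim\nu}\big[\ell(x)+Lx^2\big], \]
where $\nu$ ranges over laws on these values with mean zero. The function $f$
is convex, with slopes in $[0,1]$. The law with mean zero on two points $x<0<y$
has second moment $|x|y$. Hence $f(L)\geq L\Delta^2-\ell_0$ for $L\geq0$. Put
\[ R=2K+\log\frac{2(N+1)}\eps,\qquad\eta=\frac{\eps\Delta^2}{12K},\qquad
   L_j=\frac{2\ell_0}{\Delta^2}+\frac{jR}\eta. \]
Let $D_j$ be the slope of the chord of $f$ from $L_j$ to $L_{j+1}$. These
slopes are non-decreasing and lie in $[0,1]$. So $D_j-D_{j-1}\leq\eta$ for some
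$1\leq j\leq\lceil1/\eta\rceil$. Take $L=L_j$.

Call $\nu$ \emph{good} if its objective value at $L$ is at least $f(L)-R$.
Evaluating a good $\nu$ at $L_{j-1}$ and $L_{j+1}$ shows that its second moment
lies in $[D_{j-1}-\eta,D_j+\eta]$. So the second moments of any two good laws
differ by at most $3\eta$.

Some optimal $\nu$ is supported on at most two points. Since
$f(L)\geq L\Delta^2/2$ and $\ell\leq0$, its second moment is at least
$\Delta^2/2$. So it is supported on two points $\xi_-<0<\xi_+$, both of
absolute value at least $\Delta^2/2$. By linear programming duality there is
$g$ such that
\[ \ell^*(x):=\ell(x)+Lx^2+gx\leq f(L) \]
for all values $x$, with equality at $\xi_-$ and $\xi_+$. Taking $x=x_\pm$ and
using $f(L)\leq L$ gives $|g|\leq(L+\ell_0)/\Delta$.

Call a value $x$ \emph{heavy} if $\ell^*(x)\geq f(L)-R$. If $x\geq0$ is heavy
then the law with mean zero on $\{\xi_-,x\}$ is good. Therefore
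$|\xi_-|\,|x-\xi_+|\leq3\eta$, and so $|x-\xi_+|\leq\eps/(2K)$. In the same way
every heavy $x<0$ is within $\eps/(2K)$ of $\xi_-$.

Let $e^{a_+}$ and $e^{a_-}$ be the sums of $e^{\ell^*(x)}$ over heavy $x\geq0$
and heavy $x<0$. Both $a_\pm$ lie in $[f(L),f(L)+\log(N+1)]$. For $|s|\leq K$,
the heavy values contribute $e^{a_-+s\xi_-}+e^{a_++s\xi_+}$ to the expectation
in \eqref{eq:two}, up to a factor $e^{\pm\eps/2}$. The other values contribute
at most $(N+1)e^{f(L)-R+K}=(\eps/2)e^{f(L)-K}$, which is at most $\eps/2$ times
that sum. This proves \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}, part 2]
We are given a bipartite graph on $n$ vertices and an error parameter
$\eps_0\in(0,1)$. Put $B=n+\lceil\log(10/\eps_0)\rceil$ and
\[ q(z)=-B\sum_{uv}z_u(1-z_v), \]
where the sum is over edges, with $u$ on the left and $v$ on the right. After
complementing the right side, the Boolean $z$ with $q(z)=0$ are the independent
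sets. So $\sum_{z\in\{0,1\}^n}e^{q(z)}$ is their number, up to a factor
$1+\eps_0/10$. The polynomial $q$ is multi-affine and its quadratic
coefficients are non-negative.

Let $\eps=1/\lceil100n/\eps_0\rceil$. Let $K$ be an integer equal to a large
constant times $nB+\log N$, up to rounding. Let $\Lambda$ be given by
Lemma~\ref{lem:two}. Every use of Lemma~\ref{lem:simulate} below requires only
that $N$ exceed a fixed polynomial in $n$, $1/\eps$ and $\log N$. So we can
take $N$ polynomial in $n/\eps_0$.

\medskip\noindent\emph{Finding a gadget.}
Go through the gadgets listed by Lemma~\ref{lem:list}. For each, go through all
$L,g,a_\pm\in\eps\mathbb Z$ and $\xi_\pm\in(\eps/K)\mathbb Z$ in the ranges of
Lemma~\ref{lem:two}, subject to $|a_+-a_-|\leq\log(N+1)+1$. There are
polynomially many candidates. For each candidate and each
$s\in\eps\mathbb Z\cap[-K,K]$, estimate the first logarithm in \eqref{eq:two}
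to within $\eps$ by Lemma~\ref{lem:simulate}. Accept the candidate if all these
estimates are within $6\eps$ of the second logarithm.

With high probability all the estimates are accurate and some listed gadget is
flat. Rounding the parameters given by Lemma~\ref{lem:two} changes the left
side of \eqref{eq:two} by at most $4\eps$, so some candidate is accepted. Both
logarithms are $1$-Lipschitz in $s$. So any accepted candidate satisfies
\eqref{eq:two} with $9\eps$ in place of $\eps$, for all real $|s|\leq K$. Fix
such a candidate.

\medskip\noindent\emph{Using the gadget.}
Let $\xi_1,\dots,\xi_n$ be independent copies of $M-c$. Put
$z_u=(\xi_u-\xi_-)/(\xi_+-\xi_-)$ and
\[ Q=\sum_u(L\xi_u^2+g\xi_u)+Q_0,\qquad Q_0=q(z)+(a_--a_+)\sum_uz_u. \]
Approximate $\E e^Q$ within $e^{\pm\eps}$ by Lemma~\ref{lem:simulate}.

The polynomial $Q_0$ is affine in each $\xi_u$. When the other variables lie in
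$[-1,1]$, the coefficient of $\xi_u$ is $O(nB+\log N)$, because
$\xi_+-\xi_-\geq\Delta^2$. So it is at most $K$ in absolute value. We may
therefore apply \eqref{eq:two} to one variable at a time. Each application
replaces the law of $\xi_u$, reweighted by $e^{L\xi_u^2+g\xi_u}$, with masses
$e^{a_-}$ at $z_u=0$ and $e^{a_+}$ at $z_u=1$. It changes the total by a factor
within $e^{\pm9\eps}$. Hence
\[ \E e^Q=e^{\pm9n\eps}\;e^{na_-}\sum_{z\in\{0,1\}^n}e^{q(z)}. \]
Dividing by $e^{na_-}$ approximates the number of independent sets within
$e^{\pm\eps_0}$. This proves $\BIS\APred\csp d(\calF)$.

If $D=\{0,1\}$ and some signature is not logsupermodular, then
Lemma~\ref{lem:simulate} allows negative coefficients. The same argument with
$q(z)=-B\sum_{uv}z_uz_v$ counts independent sets in an arbitrary graph. That
problem is AP-equivalent to $\SAT$ \cite{DGGJ}, and Lemma~\ref{lem:known}(1)
gives the reverse reduction.
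\end{proof}

\section{The threshold is tractable}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Use the splittings of Lemma~\ref{lem:split}(a). Suppose that $\csp d(\calF)$
has no FPRAS. By Theorem~\ref{thm:criterion}, some active $E$ has
$\kappa(E)=\infty$. We show that the same is true for every $\calF'$ close
enough to $\calF$. Then $\csp d(\calF_n)$ is $\BIS$-hard for large $n$, which
is a contradiction.

A non-constant test stays non-constant, so $E$ is active for $\calF'$. Parts 1
and 3 of Lemma~\ref{lem:links} use fixed formulas, and depend on strict
inequalities between continuous functions of the signatures and of parameters
in compact intervals. After decreasing $J_0$, they therefore hold with the same
$J_0$ throughout a neighbourhood of $\calF$. As in the proof of
Lemma~\ref{lem:list}, $\calF$ has a gadget with strictly positive signature
whose covariance matrix has norm greater than $\chi_0$. This also persists in a
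neighbourhood. The proof of Lemma~\ref{lem:lift} uses nothing else, so
$\calF'$ has flat gadgets for all large $N$.

For a flat gadget put $\psi(s)=\log\E e^{s(M-c)}$ and
$s_0=2C\Delta^{-1}\log N$. Then $\psi(0)=0$ and $\psi(\pm s_0)\geq s_0\Delta/2$.
By convexity $\psi'(s_0)-\psi'(-s_0)\geq\Delta$, so
$\psi''(s)\geq\Delta/(2s_0)$ for some $s$. This second derivative is the
variance of $M$ in a reweighted gadget. The covariance matrix of that gadget
has norm at least $N\psi''(s)=\Omega(N/\log N)$. Hence $\kappa(E)=\infty$ for
$\calF'$.
\end{proof}

\end{document}
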